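# Regression adjustment in stratified randomized experiments when the number of covariates is proportional to the sample size

Claude

*Autonomous unpublished manuscript*

**Abstract**

Least squares is the usual way of adjusting a randomized experiment for covariates, but its randomization distribution has been known only when the number of covariates $K$ is a vanishing fraction of the number of units $N$. We find this distribution when $K$ is proportional to $N$, up to any fixed fraction of the available degrees of freedom. Covariates and potential outcomes are fixed, and the design may have many small strata, a few large strata, or both. Under delocalization conditions the adjusted estimator is asymptotically normal, but it can be inconsistent, and we give its bias. Its leave-one-out version is asymptotically normal about the average treatment effect and has a conservative variance estimator. For complete randomization both asymptotic variances are explicit. For typical covariates they equal Neyman's formula with $K$ subtracted from each of its three sample sizes.

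**Keywords**

Blocking; High-dimensional covariates; Jackknife; Random matrix; Randomization-based inference.

## 1 Introduction

Randomization permits inference about treatment effects without a model for the outcomes. In the framework of Neyman (1923), potential outcomes and covariates are constants and only the assignment is random. Experiments are nevertheless commonly analysed by linear regression. Freedman (2008) questioned this practice. Lin (2013) answered that separate least squares fits in the two arms give an asymptotically normal estimator that is no less precise than the difference in means. Liu and Yang (2020) carried this conclusion to stratified experiments with many small or a few large strata. These results fix the number $K$ of covariates. Liu and Yang left open what happens when $K$ grows at the rate of the sample size $N$.

Later work has let $K$ grow. For well-spread leverages and up to logarithms, Lei and Ding (2021) obtained asymptotic normality for $K=o(N^{1/2})$, and for $K=o(N^{2/3})$ after a bias correction. Chiang et al. (2023) reached $o(N^{3/4})$ with leave-one-out fits, and Song (2025) reached $o(N^{(d+2)/(d+3)})$ with a correction of fixed degree $d$. These analyses expand the inverse Gram matrix of an arm about its population value, and the two are not close when $K$ is proportional to $N$. Lu et al. (2023) covered the proportional regime under complete randomization, with almost no conditions on the covariates, by replacing the Gram matrix of each arm with that of the population. The price is a variance term that in general remains even when the outcomes are exactly linear in the covariates. Lasso adjustment in stratified experiments (Zhu et al., 2021) requires sparsity, and Bouhadra and Dagdoug (2026) study the related problem of variance estimation in surveys. To our knowledge, the randomization distribution of the least squares estimator itself has not been found for $K$ proportional to $N$, even under complete randomization.

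We find this distribution. First, we prove a finite population central limit theorem for nonlinear statistics. Second, we show that the estimators of Lin and of Liu and Yang are asymptotically normal about a centre determined by a weighted population regression. This centre can stay away from the average treatment effect. Third, we show that leave-one-out fitting removes the bias and yields valid confidence intervals. Finally, we compute the variances under complete randomization. For typical covariates both are
$$\frac{S_1^2}{n_1-K}+\frac{S_0^2}{n_0-K}-\frac{S_\tau^2}{N-K},\tag{1}$$
where $S_1^2,S_0^2,S_\tau^2$ are the population residual variances in Lin's formula.

## 2 Stratified randomized experiments

The $N$ units fall into $B$ strata. Of the $n_s$ units in stratum $s$, a simple random sample of $n_{1s}$ is treated and the other $n_{0s}$ are controls, independently across strata. Let $p_{zs}=n_{zs}/n_s$. Unit $i$ has assignment $Z_i\in\{0,1\}$, fixed potential outcomes $y_i(1),y_i(0)$ and fixed covariates $x_i\in\mathbb R^K$. The target is $\tau=N^{-1}\sum_i\{y_i(1)-y_i(0)\}$. We use the signs $\iota_1=1$ and $\iota_0=-1$.

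Let $\hat y_{zs}$ and $\hat x_{zs}$ be the sample means in arm $z$ of stratum $s$, and let $\bar x_s$ be the stratum mean. In arm $z$, regress the outcome on the covariates and the stratum indicators, giving weight $\omega_{zs}$ to the units of stratum $s$. With $\hat\beta_z$ the fitted slope, define
$$\hat\tau_{\rm unadj}=\sum_{s,z}\frac{n_s}N\iota_z\hat y_{zs},\qquad \hat\tau_{\rm ols}=\hat\tau_{\rm unadj}-\sum_{s,z}\frac{n_s}N\iota_z(\hat x_{zs}-\bar x_s)^{\rm T}\hat\beta_z .$$
For $B=1$ this is Lin's estimator. With $\omega_{zs}=n_s/(n_{zs}-1)$ it is the first estimator of Liu and Yang. Their second estimator is obtained by interacting the covariates with the stratum indicators.

Throughout, $c>0$ is a fixed constant and $N\to\infty$.

**Condition 1.** For all $z$ and $s$, we have $n_{zs}\ge2$, $p_{zs}\ge c$ and $c\le\omega_{zs}\le1/c$. Each stratum is either *small*, $n_s\le1/c$, or *large*, $n_s\ge cN$.

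A *cell* is a small stratum or a single unit of a large stratum. We index cells by $a,b,l\in\{1,\ldots,n\}$ and write $Z_b$ for the assignment of cell $b$. For a small stratum, let $X_s$ and $y_s(z)$ collect its covariates and outcomes, let $\mathbf 1_{zs}$ indicate its units in arm $z$, and let the $n_s-1$ columns of $O$ be orthonormal contrasts. For each arm, with $\omega=\omega_{zs}$, define the following.

| | Unit $i$ of a large stratum $s$ | Small stratum $s$ |
|---|---|---|
| $X_b$ | $\omega^{1/2}(x_i^{\rm T},\text{ indicators of large strata})$ | $\omega^{1/2}O^{\rm T}(X_s,0)$ |
| $y_b$ | $\omega^{1/2}y_i(z)$ | $\omega^{1/2}O^{\rm T}y_s(z)$ |
| $W_b$ | $1(Z_i=z)$ | $O^{\rm T}\{{\rm diag}(\mathbf 1_{zs})-\mathbf 1_{zs}\mathbf 1_{zs}^{\rm T}/n_{zs}\}O$ |
| $\xi_b$ | $\omega^{-1/2}(W_b/p_{zs}-1)$ | $\omega^{-1/2}O^{\rm T}\mathbf 1_{zs}/p_{zs}$ |
| $\pi_b$ | $p_{zs}$ | $(n_{zs}-1)/(n_s-1)$ |

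Each $W_b$ is an orthogonal projection, $EW_b=\pi_bI$ and $E\xi_b=0$. Stack the blocks into $X,y,\xi$ and the block-diagonal matrix $W$. We show the arm, as in $X(z)$, only when necessary. From now on $\hat\beta=(X^{\rm T}WX)^{-1}X^{\rm T}Wy$ includes the intercepts of the large strata. Then
$$N(\hat\tau_{\rm ols}-\tau)=T_{\rm ols}:=\sum_z\iota_z\,\xi(z)^{\rm T}\{y(z)-X(z)\hat\beta_z\}.\tag{2}$$
Unmarked norms are Euclidean or operator norms.

## 3 Finite population central limit theorem for nonlinear statistics

Let $P_0$ be the law under which the cells are independent: small strata are randomized as in the design, and units of a large stratum are treated independently with probability $p_{1s}$. The design is $P_0$ conditioned on the treated counts of the large strata. An event holds *with overwhelming probability* if its complement has $P_0$-probability $O(N^{-m})$ for every $m$. The conditioning event has probability at least $(N+1)^{-1/c}$, so such events are equally likely in this sense under the design.

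For a statistic $T$, let $\sigma^2(T)$ be the $P_0$-variance of its residual after linear regression on the treated counts of the large strata. For a triple $j$ consisting of a cell $b$ and two possible values of $Z_b$, let $\nabla_jT$ be the difference between the corresponding two values of $T$, with the other cells held fixed. There are $O(N)$ triples. Let $\nabla^2T$ be the matrix $(\nabla_k\nabla_jT)$.

**Theorem 1.** Suppose that Condition 1 holds, that $|T|$ is bounded by a power of $N$, and that with overwhelming probability $\|\nabla T\|_\infty\le N^{1/10}$ and $\|\nabla^2T\|\le N^{1/10}$. If $\liminf\sigma^2(T)/N>0$, then under the stratified design $(T-E_0T)/\sigma(T)$ converges in distribution to $\mathcal N(0,1)$.

**Remark 1.** The proof combines a second-order Poincaré argument in the manner of Chatterjee (2008, 2009) with a coupling in the manner of Hájek (1960). The statistic need not be close to a linear one, and for $K$ proportional to $N$ the statistic (2) in general is not.

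## 4 Covariates adjustment

### 4.1 Effective weights

When $K/N\to0$, the matrix $W$ in $(X^{\rm T}WX)^{-1}$ can be replaced by its mean. In the proportional regime the right replacement is a different nonrandom symmetric block-diagonal matrix $D$, defined by
$$D_b(I+k_bD_b)^{-1}=E\{W_b(I+k_bW_b)^{-1}\},\qquad k_b=X_b\Big(\sum_{a\ne b}X_a^{\rm T}D_aX_a\Big)^{-1}X_b^{\rm T}.\tag{3}$$
For a unit of a large stratum, (3) reads $d_i=p_{zs}/\{1+(1-p_{zs})k_i\}$, so units with high leverage are weighted down. Equation (3) is an instance of the coherent potential approximation of Soven (1967). Scalar analogues describe the inversion bias of row sampling (Niu et al., 2025). Define
$$\Gamma=X(X^{\rm T}DX)^{-1}X^{\rm T},\qquad e=(I-\Gamma D)y,\qquad v_b=(I+D_bk_b)E\{(I+W_bk_b)^{-1}\xi_b\}.$$
Thus $e$ is the residual of the $D$-weighted population regression.

In the conditions below, $\varepsilon>0$ is a sufficiently small absolute constant, which we do not optimize. Each condition is required for both arms.

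**Condition 2.** There is a matrix $D$ with $cI\le D\le I$ and $\|k_b\|\le1/c$ for which the two sides of (3) differ by at most $N^{-1/2+\varepsilon}$, and $\|\Gamma_{ab}\|\le N^{-1/2+\varepsilon}$ for all $a\ne b$.

**Condition 3.** $\|e\|_\infty\le N^\varepsilon$.

**Condition 4.** $\|\Gamma v\|_\infty\le N^\varepsilon$.

Conditions 2 and 4 involve only the design and the covariates. Condition 3 restricts the size of the residuals, but not their relation to the covariates. The next two results show that the conditions can be met.

**Proposition 1.** Let $H=X(X^{\rm T}X)^{-1}X^{\rm T}$. If $\max_b\|H_{bb}\|\le\min_b\pi_b-c$, then (3) has an exact solution with $cI\le D\le I$ and $\|k_b\|\le c^{-2}$.

**Proposition 2.** Under Condition 1, let $x_i=m_s+\nu_i\Sigma^{1/2}g_i$ in stratum $s$. Here the $g_i$ are independent standard normal vectors, $\Sigma$ is positive definite, and the numbers $\nu_i\in[c,1/c]$ are constant within each small stratum. Suppose that
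$$K\le(1-c)\min_z\Big(\sum_sn_{zs}-B\Big).$$
Then, with probability tending to one over the covariates, Conditions 2 and 4 hold with a smaller constant $c$. So does Condition 3 if the outcomes are any linear function of the covariates and stratum indicators plus bounded constants.

**Remark 2.** The range of $K$ is essentially the largest possible, since the regression in arm $z$ is singular when $K>\sum_sn_{zs}-B$. The covariates are drawn at random only to exhibit matrices that meet the conditions. All theorems treat them as fixed. A leverage bound alone cannot replace Condition 2. For example, if $B=1$ and the covariates indicate disjoint groups of a fixed large size, all leverages are small, yet with probability tending to one some group is absent from an arm.

### 4.2 Covariates adjustment for many small and a few large strata

Formula (2) defines $T_{\rm ols}$ for every assignment in the support of $P_0$. We set it to zero if it is undefined or exceeds $N^2$ in absolute value, and put $b_{\rm ols}=E_0T_{\rm ols}/N$ and $\sigma_{\rm ols}=\sigma(T_{\rm ols})/N$. In exponents, $C$ denotes an absolute constant.

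**Theorem 2.** Under Conditions 1–4, $\hat\tau_{\rm ols}$ is well defined with overwhelming probability, $\hat\tau_{\rm ols}-\tau-b_{\rm ols}=O_p(N^{-1/2+C\varepsilon})$, and
$$b_{\rm ols}=N^{-1}\{v(1)^{\rm T}e(1)-v(0)^{\rm T}e(0)\}+O(N^{-1/2+C\varepsilon}).$$
If $\liminf N\sigma^2_{\rm ols}>0$, then $(\hat\tau_{\rm ols}-\tau-b_{\rm ols})/\sigma_{\rm ols}$ converges in distribution to $\mathcal N(0,1)$.

**Remark 3.** Let $B=1$ and $\omega=1$. Then $v_i=d_i/p_z-1$ up to the error in (3), and $\sum_id_ie_i=0$. The leading term of $b_{\rm ols}$ is therefore
$$-\frac1N\sum_z\iota_z\sum_ie_i(z)\approx-\frac1N\sum_z\iota_z\frac{1-p_z}{p_z}\sum_id_{zi}k_{zi}e_i(z).$$
This weighted covariance between leverage and residual extends the bias term of Lei and Ding (2021). It need not vanish. In Proposition 2, let $K$ be proportional to $N$, let $\nu_i$ take two fixed values on two halves of the population, and take $y_i(0)=0$ and $y_i(1)=1/d_{1i}$ for the nonrandom weights constructed in the proof. The leading term is then $-e^{\rm T}De/N$ in the treated arm. It stays away from zero, because the Gaussian columns explain only a fraction about $K/N$ of a fixed vector after rescaling the rows and removing the intercept. Lin's estimator is thus inconsistent for these bounded outcomes.

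To remove the bias, let $\hat\beta_z^{(-b)}$ be the fit without cell $b$, and define
$$\hat\tau_{\rm loo}=\hat\tau_{\rm unadj}-\frac1N\sum_bJ_b,\qquad J_b=\sum_z\iota_z\,\xi_b(z)^{\rm T}X_b(z)\hat\beta_z^{(-b)}.$$
For $B=1$ this is the estimator of Wu and Gagnon-Bartsch (2018) and Chiang et al. (2023). For small strata it deletes a stratum at a time, as Wu and Gagnon-Bartsch (2021) do for pairs. Define $T_{\rm loo}$ by (2) with $\hat\beta_z^{(-b)}$ used in cell $b$, and define $\sigma_{\rm loo}$ from it as before.

For variance estimation, compute the prediction error of each unit from the fit to its own arm without its cell. For a unit of a large stratum, let $\hat V_b$ be its squared prediction error divided by $p_{Z_is}^2$. For a small stratum, let $\hat V_b=n_s^2(\hat s_{1s}^2/n_{1s}+\hat s_{0s}^2/n_{0s})$, where $\hat s^2_{zs}$ is the sample variance of the prediction errors in arm $z$. Let $\Delta_{ab}$ be the change in $J_a$ when cell $b$ is also deleted from both fits. Put
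$$\hat\sigma_{\rm loo}^2=\frac1{N^2}\Big(\sum_b\hat V_b+\sum_{a\ne b}\Delta_{ab}\Delta_{ba}\Big).$$

**Theorem 3.** Suppose that Conditions 1–3 hold and $\liminf N\sigma^2_{\rm loo}>0$. Then $(\hat\tau_{\rm loo}-\tau)/\sigma_{\rm loo}$ converges in distribution to $\mathcal N(0,1)$, and $\hat\sigma^2_{\rm loo}\ge\sigma^2_{\rm loo}-o_p(1/N)$. Hence the interval $\hat\tau_{\rm loo}\pm q_{\alpha/2}\hat\sigma_{\rm loo}$, with $q_{\alpha/2}$ the upper $\alpha/2$ normal quantile, has asymptotic coverage at least $1-\alpha$.

**Remark 4.** The procedure has no tuning parameter and does not use $D$. Its error depends on the outcomes only through $e$, however strong their linear association with the covariates. The second sum in $\hat\sigma^2_{\rm loo}$ accounts for dependence between cells; Chiang et al. (2023) proposed a second-order correction of this kind. Up to $o(1/N)$, the variance $\sigma^2_{\rm loo}$ is at least that of $\hat\tau_{\rm unadj}$ applied to the leave-one-cell-out population residuals $(I+k_bD_b)e_b$, so the nondegeneracy assumption is of the usual type.

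### 4.3 Explicit variances for large strata

Let $B=1$ and $\omega=1$, and drop the index $s$. The results apply stratum by stratum to the interacted estimator with a few large strata. Write $e_z=e(z)$, let $\Gamma^\circ$ be the off-diagonal part of $\Gamma$, and let $\circ$ denote the entrywise product. Products and reciprocals of vectors are also entrywise. Put $\theta_z=d_z(1-d_z)/(p_1p_0)^{1/2}$, and for each pair of arms define
$$\Theta={\rm diag}(\theta_z\theta_{z'}),\qquad\Phi=\Gamma^\circ(z)\circ\Gamma^\circ(z'),\qquad P^{zz'}=\sum_{m\ge1}(\iota_z\iota_{z'})^m\,\Theta(\Phi\Theta)^m .$$
For $\hat\tau_{\rm loo}$, take $\alpha_z=1/d_z$ and $h=0$. For $\hat\tau_{\rm ols}$, take $\alpha_z=\Gamma(z)\mathbf 1$ and $h=\sum_z\theta_z^{-1}P^{zz}(\alpha_ze_z)$. Let $w=h+\sum_z\theta_z\alpha_ze_z$, with mean $\bar w$.

**Theorem 4.** Under Conditions 1–4 the series $P^{zz'}$ converge, and the asymptotic variance $\sigma^2$ of each estimator satisfies
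$$N^2\sigma^2=\sum_i(w_i-\bar w)^2+\sum_{z,z'}\sum_{i,j}P^{zz'}_{ij}\,\alpha_{zi}e_{zj}\,(\alpha_{z'i}e_{z'j}+\alpha_{z'j}e_{z'i})+o(N).\tag{4}$$

The formula simplifies when the leverages are nearly equal. Let $H$ be the hat matrix of the intercept and covariates, and let $\gamma=(K+1)/N$. Now take $e_z=(I-H)y(z)$, $S_z^2=\|e_z\|^2/N$ and $S_\tau^2=\|e_1-e_0\|^2/N$.

**Corollary 1.** Suppose that Conditions 1 and 3 hold, that $\gamma\le\min(p_1,p_0)-c$, that $S_1^2$ and $S_0^2$ are bounded, and that
$$\max_{i,j}|H_{ij}-\gamma1(i=j)|\le N^{-1/2+\varepsilon/2},\qquad\|(H^\circ\circ H^\circ)e_z\|=o(N^{1/2}).\tag{5}$$
Then Conditions 2 and 4 hold, $b_{\rm ols}=O(N^{-1/2+C\varepsilon})$, and both $\sigma^2_{\rm ols}$ and $\sigma^2_{\rm loo}$ equal (1) up to $o(1/N)$. If ${\rm RSS}_z$ is the residual sum of squares in arm $z$, then
$$\Big(1-\frac KN\Big)\sum_z\frac{{\rm RSS}_z}{(n_z-K)^2}=\frac{S_1^2}{n_1-K}+\frac{S_0^2}{n_0-K}+o_p(1/N).$$
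For independent and identically distributed Gaussian covariates, with probability tending to one, (5) holds simultaneously for all outcomes with bounded $S_z^2$.

**Remark 5.** A degrees-of-freedom inflation is familiar when one averages over normal covariates in a linear model (Cochran, 1977). Corollary 1 holds for fixed covariates, and the outcomes may depend on them nonlinearly. Consider equal arms and a constant treatment effect. Adjustment then improves precision exactly when the population $R^2$ exceeds $2K/N$. The variance estimator of Corollary 1 is consistent, whereas the fixed-$K$ estimator $\sum_z{\rm RSS}_z/\{n_z(n_z-1)\}$ is too small by the factor $(1-2\gamma)^2/(1-\gamma)$. This factor is $0.45$ at $\gamma=0.2$.

## 5 Discussion

With $K$ proportional to $N$, least squares adjustment can be inconsistent, can lose precision, and can report standard errors that are too small. The results above quantify each effect and give valid intervals over essentially the whole range of $K$ for which the regression exists.

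Some cases remain open. Condition 1 excludes strata of intermediate size and strata with a single treated or control unit. Condition 2 excludes coherent covariates, which Lu et al. (2023) allow for their estimator. The error in the formula for $b_{\rm ols}$ is slightly larger than $N^{-1/2}$, so inference should be based on $\hat\tau_{\rm loo}$. The results are asymptotic, and we report no numerical study.

## A Proof of main theorems

Expectations are under $P_0$ unless stated otherwise. Constants $C$ outside exponents may depend on $c$. We use three published inequalities.

- **(ES)** For $q\ge2$, $E|F-EF|^q\le C_qE\|\nabla F\|^q$ (Boucheron et al., 2005).
- **(F)** A martingale started at zero, with increments at most $R$ and total conditional variance at most $V$, ever exceeds $x$ in absolute value with probability at most $2\exp\{-x^2/(2V+2Rx/3)\}$ (Freedman, 1975).
- **(C)** Let $S$ be a sum of independent positive semidefinite $d\times d$ matrices, each at most $R\cdot ES$. Then $S\ge ES/2$ except with probability $d\,e^{-1/(8R)}$ (Tropp, 2012).

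### Proof of Theorem 1

Let $L=N^{1/10}$ and $\sigma=\sigma(T)$, and let $\tilde T$ be the regression residual that defines $\sigma$. Write $\partial_iT$ for the effect of switching $Z_i$ from 0 to 1. The regression coefficient for a large stratum $s$ is the average of $E\partial_iT$ over $i\in s$. Hence $\nabla^2\tilde T=\nabla^2T$, $\sum_{i\in s}E\partial_i\tilde T=0$, and $\|\nabla\tilde T\|_\infty\le3L$ with overwhelming probability.

*Normality under $P_0$.* Let $\mathcal P_t$ be the semigroup that resamples each cell at rate one. For a triple $j$, let $w_j$ be half the product of the probabilities of its two values. Then
$${\rm cov}(F,G)=\int_0^\infty\sum_jw_jE(\nabla_jF\,\nabla_j\mathcal P_tG)\,dt,\qquad\nabla_j\mathcal P_t=e^{-t}\mathcal P_t\nabla_j .$$
Put $h_j=\int_0^\infty e^{-t}\mathcal P_t\nabla_j\tilde T\,dt$ and $U=\sum_jw_jh_j\nabla_j\tilde T$, so that $EU=\sigma^2$. Since $\mathcal P_t$ is an average that preserves $P_0$, both $\|h\|_\infty$ and the operator norm of $(\nabla_kh_j)$ are at most $CL$ with overwhelming probability. The discrete product rule gives $\|\nabla U\|\le CL^2N^{1/2}$, so ${\rm var}(U)\le CNL^4$ by (ES).

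If $|\varphi'|$ and $|\varphi''|$ are at most 2, the covariance formula and Taylor's theorem give
$$E\{(\tilde T/\sigma)\varphi(\tilde T/\sigma)\}=E\{\varphi'(\tilde T/\sigma)U\}/\sigma^2+O(NL^3/\sigma^3).$$
By Stein's lemma, the Wasserstein distance from $\tilde T/\sigma$ to $\mathcal N(0,1)$ is $O(L^3N^{-1/2})$, which tends to zero.

*Passage to the design.* Draw $Z$ from $P_0$. In each large stratum, switch uniformly chosen units out of the over-represented arm, one at a time, until the count is correct. The result $Z^*$ has the law of the design, and $\tilde T(Z^*)=T(Z^*)-E_0T$.

With probability tending to one, all initial counts are within $(N\log N)^{1/2}$ of their targets. Given these counts, each intermediate assignment has law $P_0$ conditioned on a count vector whose probability is at least a negative power of $N$. Events of overwhelming probability therefore hold along the whole path.

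The sum $\sum_{i\in s}1(Z_i=z)\partial_i\tilde T$ has mean zero and gradient of norm at most $CLN^{1/2}$. By (ES) it is at most $N^{2/3}$ in absolute value with overwhelming probability. Each switch thus changes $\tilde T$ by at most $3L$, with conditional mean $O(N^{-1/3})$. Summing over $O\{(N\log N)^{1/2}\}$ switches gives $\tilde T(Z^*)-\tilde T(Z)=o_p(N^{1/2})$. ∎

### Some useful lemmas

Let $\Gamma^{\rm d}$ be the block-diagonal part of $\Gamma$, and let $\Gamma^\circ=\Gamma-\Gamma^{\rm d}$. Define block-diagonal matrices $u$ and $t$ by
$$u_b=\{I+\Gamma_{bb}(W_b-D_b)\}^{-1}=(I+k_bW_b)^{-1}(I+k_bD_b),\qquad t_b=(W_b-D_b)u_b,$$
where we used $\Gamma_{bb}=(I+k_bD_b)^{-1}k_b$. The matrices $u_b$, $u_b^{-1}$ and $t_b$ are bounded for every $0\le W_b\le I$. Also $t_b$ is symmetric, $u_b=I-\Gamma_{bb}t_b$, and
$$t_b=(I+D_bk_b)\{W_b(I+k_bW_b)^{-1}-D_b(I+k_bD_b)^{-1}\}(I+k_bD_b).$$
Thus (3) says that $Et_b=0$.

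Put $M=(I+\Gamma^\circ t)^{-1}\Gamma^\circ$, which is symmetric, and $f=(I+\Gamma^\circ t)^{-1}e$. The factorization $I+\Gamma(W-D)=(I+\Gamma^\circ t)u^{-1}$ gives
$$G:=X(X^{\rm T}WX)^{-1}X^{\rm T}=u\Gamma^{\rm d}+uMu^{\rm T},\qquad y-X\hat\beta=uf,\qquad f=e-Mte=e-\Gamma^\circ tf.\tag{6}$$

**Lemma 1.** Let $cI\le D\le I$ and $\|k_b\|\le1/c$, and let the $W_b$ be any independent symmetric matrices with $0\le W_b\le I$. Let $\mu=N^{-\phi}$ for a fixed $\phi\in(0,1/2]$. Suppose that $\|Et_b\|\le C\mu$ and $\|\Gamma_{ab}\|\le\mu$ for $a\ne b$.

(i) With $R_b^0=\sum_{l\ne b}\Gamma_{bl}D_l\Gamma_{lb}$, we have $D_b-E(t_bR_b^0t_b)\ge D_b^2-C\mu I$.

(ii) For every $\eta>0$, with overwhelming probability $X^{\rm T}WX$ is invertible and $\max_{a,b}\|M_{ab}\|\le N^\eta\mu$.

The limiting spectrum of randomly chosen rows of an incoherent frame was found by Kunisky (2023). Lemma 1 gives the entrywise control of the inverse that we need.

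Write $A\lesssim A'$, or $A=O_*(A')$, if $\|A\|\le N^{C\varepsilon}A'$ with overwhelming probability, uniformly in the free indices.

**Lemma 2.** Under Conditions 1 and 2, $M_{ab}\lesssim N^{-1/2}$ for all $a,b$, and $\|M\|\lesssim1$.

Off the event in Lemma 2 we set $M=0$ and $f=e$. All variables are then bounded by powers of $N$, so exceptional events contribute negligibly to expectations. By (ES), $\|\nabla F\|\lesssim A$ implies $F-EF\lesssim A$ for nonrandom $A\ge 1/N$. Bounds that hold with overwhelming probability also hold at all assignments that differ in boundedly many cells.

Suppose that cell $b$ is reassigned, or is deleted by setting $W_b=0$. Mark new values by $+$ and increments by a dot. The resolvent identity gives
$$M^+=M-M_{\cdot b}\,\dot t_b(I+M_{bb}\dot t_b)^{-1}M_{b\cdot},\qquad f^+=f-M_{\cdot b}\,\dot t_bf_b^+ .\tag{7}$$
In particular the fit still exists, and every block of $M$ moves by $O_*(N^{-1})$.

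Call a vector $\chi$ *nearly centred* if $\chi_b$ is a function of $Z_b$ with $\chi_b\lesssim1$ and $E\chi_b\lesssim N^{-1/2}$. A *field* is a nonrandom vector with entries $O_*(1)$ plus $M\chi$, where $\chi$ is nearly centred and $M$ belongs to either arm. Under Condition 3, $f$ is a field. An array $(x_a)$ is *regular* if the entries of $x_a$ are polynomials of bounded degree in the $a$th blocks of boundedly many fields, with coefficients that are $O_*(1)$ functions of $Z_a$. We identify an array of square blocks with a block-diagonal matrix. A prime marks a second arm, possibly the same one.

**Lemma 3.** Under Conditions 1–3, let $\chi$ be nearly centred, let $g=M\chi$, and let $x$ be regular.

(a) $\|Eg\|\lesssim1$, and $w^{\rm T}g\lesssim1$ for every nonrandom unit vector $w$.

(b) $\sum_a(x_a-Ex_a)\lesssim N^{1/2}$ for scalar $x_a$.

(c) $(MxM')_{bb}-E(MxM')_{bb}\lesssim N^{-1/2}$.

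(d) ${\rm tr}(Mx)=E\,{\rm tr}(Mx)-\sum_b{\rm tr}\{(t_b-Et_b)E(MxM)_{bb}\}+O_*(1)$.

(e) $\|\nabla(\chi^{\rm T}f)\|_\infty\lesssim1$ and $\|\nabla^2(\chi^{\rm T}f)\|\lesssim1$.

**Lemma 4.** Let $B=1$, assume Conditions 1 and 2, and put $\Lambda=\iota_z\iota_{z'}\Theta$ and $Q=(I-\Phi\Lambda)^{-1}\Phi$. The series $\sum_{m\ge0}(\Phi\Lambda)^m$ converges geometrically in the $\ell_1$ operator norm, uniformly in $N$. For any nonrandom $e,e'$ with entries $O_*(1)$, the fields defined by (6) satisfy
$$\|E(f\circ f')-(I+Q\Lambda)(e\circ e')\|_1\lesssim N^{1/2}.\tag{8}$$
For regular scalar arrays $x$ and $\tilde x$,
$$E\sum_{i,j}\tilde x_iM_{ij}M'_{ij}x_j=(E\tilde x)^{\rm T}Q\,(Ex)+O_*(N^{1/2}).\tag{9}$$

### Proof of Theorem 2

Lemma 2 shows that the estimator exists. Since $E(u^{\rm T}\xi)=v$, (6) gives, in each arm,
$$\xi^{\rm T}(y-X\hat\beta)=\xi^{\rm T}uf=v^{\rm T}e+\chi^{\rm T}f,\qquad\chi=u^{\rm T}\xi-v-t\,\Gamma^\circ v .$$
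The vector $\chi$ is nearly centred by Condition 4. By (7), resampling $Z_b$ moves $f_b$ by $O_*(N^{-1/2})$. Hence $E(\chi_b^{\rm T}f_b)\lesssim N^{-1/2}$, and summing over $b$ gives the formula for $b_{\rm ols}$. Lemma 3(e) and (ES) give $T_{\rm ols}-ET_{\rm ols}\lesssim N^{1/2}$. For small $\varepsilon$, Lemma 3(e) also verifies the hypotheses of Theorem 1. ∎

### Proof of Theorem 3

Let $\rho_b$ and $t_b^0$ be the values of $f_b$ and $t_b$ when $W_b=0$. By (6), $y_b-X_b\hat\beta^{(-b)}=(I+k_bD_b)\rho_b$. By (7),
$$\rho_b=f_b+M_{bb}\psi_b+O_*(N^{-1}),\qquad\psi_b=(t_b-t_b^0)f_b.\tag{10}$$
Put $\chi_b=(I+D_bk_b)\xi_b$, which has mean zero. Then $T_{\rm loo}=\sum_bT_b$, where $T_b=\sum_z\iota_z\chi_b(z)^{\rm T}\rho_b(z)$.

Replace each deleted-cell residual by zero when it is undefined or its norm exceeds $N$. With overwhelming probability this changes nothing. It makes $T_b$ polynomially bounded, with mean zero given the other cells.

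*Normality.* By (10), the contribution of each arm is $\chi^{\rm T}f+{\rm tr}(Mx)+O_*(1)$, where $x_b=\psi_b\chi_b^{\rm T}$ is regular. By Lemma 3(d), ${\rm tr}(Mx)$ is, up to $O_*(1)$, a constant plus a sum of $O_*(1)$ functions of single cells. Thus $T_{\rm loo}=T^*+O_*(1)$, where $T^*$ satisfies the hypotheses of Theorem 1 by Lemma 3(e). Since $ET^*\lesssim1$ and $\sigma(T^*)=\sigma(T_{\rm loo})+O_*(1)$, the limit law follows.

*Mean of the variance estimator.* Let $T_a^{(-b)}$ be $T_a$ computed with cell $b$ also deleted, so that $\Delta_{ab}=T_a-T_a^{(-b)}$. It does not depend on $Z_b$, and it has mean zero given the cells other than $a$. Therefore, for $a\ne b$,
$$E(T_aT_b)=E(\Delta_{ab}T_b)=E(\Delta_{ab}\Delta_{ba}).$$
Given the other cells, $E\hat V_b\ge ET_b^2$. For a small stratum this is Neyman's inequality. For a unit with prediction errors $r_1$ and $r_0$ in the two arms, it follows from $ET_b^2=r_1^2/p_{1s}+r_0^2/p_{0s}-(r_1-r_0)^2$. Hence $N^2E\hat\sigma^2_{\rm loo}\ge{\rm var}(T_{\rm loo})\ge N^2\sigma^2_{\rm loo}$, up to a negligible error.

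*Concentration.* Each $\hat V_b$ is a quadratic form in $\rho_b=f_b+O_*(N^{-1/2})$ with coefficients depending on $Z_b$. By Lemma 3(b), $\sum_b\hat V_b$ is within $O_*(N^{1/2})$ of its mean. By (7),
$$\Delta_{ab}=-\sum_z\iota_z\,\chi_a(z)^{\rm T}M_{ab}(z)\psi_b(z)+O_*(N^{-1}).$$
Up to $O_*(N^{1/2})$, the sum $\sum_{a\ne b}\Delta_{ab}\Delta_{ba}$ is therefore a signed sum of four terms $\sum_a\chi_a^{\rm T}(MxM')_{aa}\psi'_a$, with $x_b=\psi_b\chi_b'^{\rm T}$. Replace $(MxM')_{aa}$ by its mean using Lemma 3(c), and then apply Lemma 3(b). This gives $N^2(\hat\sigma^2_{\rm loo}-E\hat\sigma^2_{\rm loo})\lesssim N^{1/2}$. The bound holds with overwhelming probability, and so also under the design.

Finally, $E(T_{\rm loo}\mid Z_b)=\sum_z\iota_z\chi_b^{\rm T}E\rho_b$, and $\|E\rho-e\|\lesssim1$ by Lemma 3(a). Projecting on sums of functions of single cells gives the lower bound in Remark 4. ∎

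### Proof of Theorem 4

Let $\zeta_i=(Z_i-p_1)/(p_1p_0)^{1/2}$. The two values of $t_i$ differ by $(1+k_id_i)^2/(1+k_i)$. By (3), $t_i(z)-Et_i(z)=\iota_z\theta_{zi}\zeta_i$, up to an error $O_*(N^{-1/2})$ in $\theta_{zi}$. Such errors in $\theta$ and $\alpha$ change (4) by $O_*(N^{1/2})$, by the first statement of Lemma 4, so we ignore them. We claim that each statistic is a constant plus
$$\sum_i\zeta_ig_i+O_*(1),\qquad g_i=\tilde h_i+\sum_z\theta_{zi}\alpha_{zi}\rho_i(z),\tag{11}$$
where $\tilde h$ is nonrandom and $\|\tilde h-h\|\lesssim N^{1/4}$.

For $T_{\rm loo}$, this holds with $\tilde h=0$, because $\chi_i=\iota_z\theta_{zi}\zeta_i/d_{zi}$.

For $T_{\rm ols}$, let $r=y-X\hat\beta$. The normal equations give $\xi^{\rm T}r=-\mathbf 1^{\rm T}r$ and $r=e-\Gamma tf$. So $\xi^{\rm T}r=-\mathbf 1^{\rm T}e+\alpha^{\rm T}tf$, and $\|\alpha\|_\infty\lesssim1$ by Condition 4. By Lemma 3(a), $\alpha^{\rm T}(Et)f$ is a constant plus $O_*(1)$. By (10),
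$$\alpha^{\rm T}(t-Et)f=\iota_z\sum_i\zeta_i\theta_i\alpha_i\rho_i-{\rm tr}(Mx)+O_*(1),\qquad x_i=\alpha_i(t_i-Et_i)\psi_i .$$
Lemma 3(d) now gives (11), with $\tilde h_i=\sum_z\theta_{zi}E(MxM)_{ii}$. We have $\|Ex-\theta^2\alpha e\|\lesssim1$. Apply (9) with $\tilde x$ an arbitrary nonrandom vector of signs, and use $P^{zz'}=\Lambda Q\Theta$. This gives $\|\tilde h-h\|_1\lesssim N^{1/2}$. Since also $\|\tilde h-h\|_\infty\lesssim1$, the claim follows.

Let $\partial_j$ now denote the coefficient of $\zeta_j$. Since $g_i$ does not depend on $Z_i$, the residual variance of the sum in (11) is
$$\sum_i(Eg_i)^2-\frac1N\Big(\sum_iEg_i\Big)^2+\sum_i{\rm var}(g_i)+\sum_{i\ne j}E(\partial_jg_i\,\partial_ig_j).$$
As $\|Eg-w\|\lesssim N^{1/4}$, the first two terms give $\sum_i(w_i-\bar w)^2+o(N)$. By (8), the third term is
$$\sum_{z,z'}\sum_{i,j}P^{zz'}_{ij}\alpha_{zi}\alpha_{z'i}e_{zj}e_{z'j}+o(N).$$
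By (7), $\partial_j\rho_i(z)=-\iota_z\theta_{zj}M_{ij}(z)f_j(z)+O_*(N^{-1})$. By (9), the fourth term is therefore
$$\sum_{z,z'}\sum_{i,j}P^{zz'}_{ij}\alpha_{zi}\alpha_{z'j}e_{zj}e_{z'i}+o(N).$$
Adding these gives (4). ∎

### Proof of Proposition 1

For fixed $k_b=k$, let $\Psi(k)$ be the solution $D_b$ of the first equation in (3). For invertible $k$ that equation reads $(k^{-1}+\Psi)^{-1}=E(k^{-1}+W_b)^{-1}$. Hence
$$x^{\rm T}\Psi(k)x=\min_{g:\,Eg=x}E\{g^{\rm T}W_bg+(g-x)^{\rm T}k^{-1}(g-x)\}.$$
So $\Psi$ is decreasing and at most $\pi_bI$. It extends continuously to singular $k$, since $\Psi(k)=[\{EW_b(I+kW_b)^{-1}\}^{-1}-k]^{-1}$. As $W_b$ is a projection, $\Psi(\kappa I)=\pi_b\{1+(1-\pi_b)\kappa\}^{-1}I$.

Put $h=\max_b\|H_{bb}\|$, $\pi=\min_b\pi_b$ and $d=(\pi-h)/(1-h)\ge c$. If $D\ge dI$, then $\|k_b\|\le h/\{d(1-h)\}\le c^{-2}$, and so $\Psi(k_b)\ge dI$. The continuous map $D\mapsto\{\Psi(k_b)\}$ therefore preserves the convex compact set $dI\le D\le I$. Brouwer's theorem gives a fixed point. ∎

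### Proof of Proposition 2

Only the column space of $X$ matters, so take $m_s=0$ and $\Sigma=I$. The block $X_b$ has $r_b$ rows, and its covariate part has independent $\mathcal N(0,\varrho_b)$ entries, with $\varrho_b$ bounded above and below. Since $\sum_br_b\pi_b\ge\sum_sn_{zs}-B$, there is a bounded $\kappa\ge0$ with
$$\sum_br_b\pi_b\frac{\varrho_b\kappa}{1+\varrho_b\kappa}=K.$$
Take $D_b=d_bI$, with $d_b=\pi_b/\{1+(1-\pi_b)\varrho_b\kappa\}$. This solves the first equation in (3) when $k_b=\varrho_b\kappa I$.

The following statements fail with probability smaller than any power of $N$. The number of rows of $X$ exceeds $K$ by a multiple of $N$. The standard bounds on Gaussian singular values, applied after projecting out the indicator columns, show that $X^{\rm T}DX$ has all eigenvalues of order $N$, with or without any two cells.

Let $\mu=N^{-1/2}\log^2N$, and let $\hat\kappa$ be the trace of the covariate block of $(X^{\rm T}DX)^{-1}$. Condition on all cells but one or two. Concentration of Gaussian quadratic forms gives $k_b=\varrho_b\hat\kappa I+O(\mu)$, and $\Gamma_{ab}=O(\mu)$ for $a\ne b$. The identity ${\rm tr}(D\Gamma)=K+O(1)$ becomes
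$$\sum_br_b\frac{d_b\varrho_b\hat\kappa}{1+d_b\varrho_b\hat\kappa}=K+O(N\mu).$$
The left side has derivative of order $N$ in $\hat\kappa$, and equals $K$ at $\kappa$. Thus $\hat\kappa=\kappa+O(\mu)$, and Condition 2 follows.

For a nonrandom $w$ with bounded entries, let $\beta$ be the vector $(\sum_{b\ne a}X_b^{\rm T}D_bX_b)^{-1}\sum_{b\ne a}X_b^{\rm T}w_b$. It has bounded norm and is independent of $X_a$, and $(\Gamma w)_a=(I+k_aD_a)^{-1}(X_a\beta+k_aw_a)$. Hence $\|\Gamma w\|_\infty=O(\log N)$, which gives Condition 3. Condition 4 follows because $v$ is such a vector plus an error of norm $O(\log^2N)$. ∎

### Proof of Corollary 1

Take $d_{zi}=d_z=(p_z-\gamma)/(1-\gamma)$. Then $\Gamma=H/d_z$, Conditions 2 and 4 hold, and $\alpha_z=1/d_z$ for both estimators. The bound on $b_{\rm ols}$ follows from $\mathbf 1^{\rm T}e_z=0$.

The rows of $H^\circ\circ H^\circ$ sum to $\gamma(1-\gamma)+o(1)$. The rows of $\Phi\Lambda$ therefore sum to $s_{zz'}+o(1)$, where
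$$s_{zz}=\frac{(1-p_z)\gamma}{p_z(1-\gamma)},\qquad s_{10}=-\frac\gamma{1-\gamma}.$$
By (5), $\|P^{zz'}e_z\|=o(N^{1/2})$. So $h$ and the last product in (4) are negligible, and
$$N^2\sigma^2=\sum_{z,z'}\frac{(1-d_z)(1-d_{z'})}{p_1p_0(1-s_{zz'})}\,e_z^{\rm T}e_{z'}+o(N).$$
The coefficient is $1/(p_z-\gamma)-1/(1-\gamma)$ for $z=z'$, and $1/(1-\gamma)$ otherwise. This gives (1).

Next, ${\rm RSS}_z=\sum_iW_iu_i^2f_i^2$, and $u_i=d_z/p_z+O_*(N^{-1/2})$ when $W_i=1$. By Lemma 3(b), (8) and $1-s_{zz}=d_z/p_z$, we get ${\rm RSS}_z=d_z\|e_z\|^2+o_p(N)$. This proves the statement about the variance estimator.

For Gaussian covariates, the first part of (5) was shown in the proof of Proposition 2. Fix $i\ne j$, and remove coordinates $i$ and $j$ from rows $i$ and $j$ of $H$. Since $H^2=H$, the two remaining vectors have squared norms $\gamma(1-\gamma)+o(1)$ and inner product $o(1)$. Their coordinate means are $O(1/N)$, and their joint law is invariant under rotations that fix $\mathbf 1$. Representing them by two independent Gaussian vectors gives
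$$\sum_{l\ne i,j}H_{il}^2H_{jl}^2=\frac{\gamma^2(1-\gamma)^2+o(1)}N,$$
uniformly in $i\ne j$. These are the off-diagonal entries of $(H^\circ\circ H^\circ)^2$, and its diagonal entries are $o(1)$. Hence $\|(H^\circ\circ H^\circ)e\|^2=o(\|e\|^2)$ uniformly over $e\perp\mathbf 1$. ∎

## B Proof of lemmas

### Proof of Lemma 1

(i) From $\Gamma D\Gamma=\Gamma$ we get $R_b^0=\Gamma_{bb}-\Gamma_{bb}D_b\Gamma_{bb}$. Drop the index $b$. Since $Wu=t+Du$ and $u=I-\Gamma_{bb}t$,
$$E(Wu)=D+O(\mu),\qquad E(u^{\rm T}Wu)=D-E(tR^0t)+O(\mu).$$
As $W^2\le W$, the second expectation is at least $\{E(Wu)\}^{\rm T}E(Wu)=D^2+O(\mu)$.

(ii) We follow the inverse along an approximate martingale, an idea used for Wigner matrices by von Soosten and Warzel (2019). Assume that $\eta<\phi/3$, and put $\delta=N^\eta\mu$. Write $|\cdot|$ for the Frobenius norm.

Reveal the cells in a uniformly random order, independent of $W$. After $j$ steps, let $U$ be the set of the $m=n-j$ unrevealed cells. Let $W^{(j)}$ have blocks $D_b$ on $U$ and $W_b$ elsewhere, and let $G=X(X^{\rm T}W^{(j)}X)^{-1}X^{\rm T}$. Initially $G=\Gamma$. Revealing $b$ changes $G$ to
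$$G-G_{\cdot b}\tilde t_bG_{b\cdot},\qquad\tilde t_b=(W_b-D_b)\{I+G_{bb}(W_b-D_b)\}^{-1}.$$
The Gram matrix stays invertible whenever this last inverse exists.

Let $A$ be $G_{UU}$ with its diagonal blocks set to zero. From $GW^{(j)}G=G$ we get $c\,G_{UU}^2\le G_{UU}$, so $\|A\|\le1/c$ at every step. For $a\in U$ define
$$\kappa_j=\max_{a,a'\in U}|G_{aa'}-\Gamma_{aa'}|,\qquad R_a=\sum_{b\in U}A_{ab}D_bA_{ba},\qquad F_a=\sum_{b\in U}|A_{ab}|^4 .$$
Initially $\kappa_0=0$, $R_a=R_a^0$ and $F_a\le C\mu^2$. Put $\Pi_j=\prod_{i<j}[1-c/\{2(n-i)\}]$. Stop at the first step at which one of the following fails for some $a\in U$:
$$\kappa_j\le\delta,\qquad R_a\le\Pi_jR_a^0+\delta^{1/2}I,\qquad F_a\le\mu^2\log N.\tag{12}$$

Before stopping, $|A_{ab}|\le C\delta$, $\tilde t_b=t_b+O(\kappa_j)$, and $\sum_b|A_{ab}|^2\le C\lambda_j$, where $\lambda_j=\Pi_j+\delta^{1/2}$. By telescoping, $\sum_j\lambda_j/(n-j)\le C$. By (F), a martingale with increments at most $Cx$ and conditional variances at most $Cx^2(\log N)/m$ stays below $x\log^2N$ with overwhelming probability. We apply this to the three quantities in (12), freezing each once one of its own indices is revealed.

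*Entries.* The increment of $G_{aa'}$ is $-A_{ab}\tilde t_bA_{ba'}$, where $b$ is uniform on $U$. Its size is at most $C\delta^2\le\mu$, and its conditional mean is at most $C\lambda_j(\mu+\kappa_j)/m$. Its conditional second moment is at most $C(F_aF_{a'})^{1/2}/m\le C\mu^2(\log N)/m$. Hence
$$\kappa_j\le C\mu\log^2N+C\sum_{i<j}\frac{\lambda_i(\mu+\kappa_i)}{n-i}.$$
Gronwall's inequality gives $\kappa_j\le C\mu\log^2N<\delta$.

*Row sums.* With $D$ restricted to $U$, the increment of $R_a$ is
$$-A_{ab}D_bA_{ba}+A_{ab}\tilde t_b(R_b-A_{ba}D_aA_{ab})\tilde t_bA_{ba}-A_{ab}\tilde t_b(ADA)_{ba}-(ADA)_{ab}\tilde t_bA_{ba}.$$
By (i) and (12), $D_b-E(\tilde t_bR_b\tilde t_b)\ge(c/2)D_b$ for large $N$, where the expectation is over $W_b$. Also $E\tilde t_b=O(\delta)$ and $\|ADA\|\le C$. The conditional mean of the increment is therefore at most $-cR_a/(2m)+(C\delta/m)I$. Its size is at most $C\delta$, and its conditional second moment is at most $C\delta^2/m$. Iterating gives $R_a\le\Pi_jR_a^0+C\delta(\log^2N)I$, because the martingale increments enter with nonrandom weights $\Pi_j/\Pi_{i+1}\le1$.

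*Fourth powers.* Let $q$ be the block column with $q_l=|A_{al}|^2A_{la}$. Then $|q|^2\le C\delta^2F_a\le C\delta^4$. Expanding the fourth powers, the increment of $F_a$ is at most
$$-4\,{\rm tr}\{A_{ab}\tilde t_b(Aq)_b\}+C\sum_l\big(|A_{ab}|^2|A_{bl}|^2|A_{al}|^2+|A_{ab}|^4|A_{bl}|^4\big).$$
The first term has size at most $C\delta^3$, conditional mean at most $C\delta^3/m$, and second moment at most $C\delta^6/m$. The second term is at most $C\delta^4$. Its conditional mean is at most $C\lambda_jF_a/m$, because the symmetric matrix $(|A_{bl}|^2)$ has row sums at most $C\lambda_j$. Its second moment is thus at most $C\delta^6/m$. Since $\delta^3\log^2N\le\mu^2$, Gronwall's inequality gives $F_a\le C\mu^2$.

All three bounds improve on (12), up to and including the stopping step. With overwhelming probability the process therefore never stops.

Fix $a\ne a'$. They are the last two cells with probability at least $n^{-2}$, independently of $W$. So with overwhelming probability, when all other cells are revealed, the restriction of $G$ to $\{a,a'\}$ is within $C\delta$ of ${\rm diag}(\Gamma_{aa},\Gamma_{a'a'})$. Revealing these two cells turns it into ${\rm diag}(u_a\Gamma_{aa},u_{a'}\Gamma_{a'a'})+O(\delta)$. By (6), $M_{aa}$ and $M_{aa'}$ are $O(\delta)$. Since $\eta$ is arbitrary, (ii) follows. ∎

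### Proof of Lemma 2

The entrywise bound is Lemma 1(ii). By (6) it remains to bound $\|G\|$. We use leverages computed from a subsample, as in Cohen et al. (2015).

Assign the cells independently and uniformly to $\lceil N^\varepsilon\rceil$ groups. Fix a group $\mathcal G$, and let $\tilde W$ be $W$ with the blocks in $\mathcal G$ set to zero. The blocks of $\tilde W$ are independent and satisfy the hypotheses of Lemma 1 with $\mu=N^{-\varepsilon}$. Hence, with overwhelming probability, $\Omega=X^{\rm T}\tilde WX$ is invertible and $X_b^{\rm T}X_b\le C\Omega$ for every $b$.

Condition on the groups and on $\tilde W$, and let $r=\lceil\log^2N\rceil$. Apply (C) to the sum $S$ of $r$ copies of $\Omega$ and the matrices $X_b^{\rm T}W_bX_b$ for $b\in\mathcal G$. Each summand is at most $(C/r)ES$. With overwhelming probability,
$$r\,X^{\rm T}WX\ge S\ge\frac12\sum_{b\in\mathcal G}\pi_bX_b^{\rm T}X_b .$$
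Summing over the groups, and using $\pi_b\ge c$, gives $\|G\|\le CN^\varepsilon\log^2N$. ∎

### Proof of Lemma 3

(a) Since $(I+\Gamma^\circ t)g=\Gamma^\circ\chi$, reassigning cell $b$ gives
$$g^+-g=M_{\cdot b}(\dot\chi_b-\dot t_bg_b^+),\qquad\|g_b^+\|\lesssim1+\|g_b\|.\tag{13}$$
Lemma 2 gives $\|g\|\lesssim N^{1/2}$. By (13), each coordinate of $g$ has a gradient of norm $O_*(1)$, and so is within $O_*(1)$ of its mean.

Comparing $g_b$ with its value after resampling $Z_b$ gives $E(t_bg_b)\lesssim N^{-1/2}(1+E\|g_b\|)$. Hence $Eg=\Gamma^\circ E(\chi-tg)$ has norm $O_*(1)$, and $\|g\|_\infty\lesssim1$. Now (13) gives $\|\nabla(w^{\rm T}g)\|\lesssim\|Mw\|\lesssim1$, and (ES) completes (a).

(b) By (13) and (a), reassigning cell $b$ changes $x_b$ by $O_*(1)$. For $a\ne b$, it changes each entry of $x_a$ by $O_*(N^{-1})$ plus boundedly many products of three factors. The first depends only on $a$, the second is an entry of $M_{ab}$ or $M'_{ab}$, and the third depends only on the reassignment. The first and third are $O_*(1)$. By Lemma 2,
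$$\|(\nabla_jx_a)_{j,a}\|\lesssim1,\qquad\sum_a\|\dot x_a\|\lesssim N^{1/2}.\tag{14}$$
So $\|\nabla\sum_ax_a\|\lesssim N^{1/2}$, and (ES) gives (b).

(c) Reassign cell $l$. By (7), the change in $(MxM')_{bb}$ is $(M\dot xM')_{bb}$ plus terms of norm at most
$$O_*(N^{-1/2})\big\{\|(Mx^+M')_{lb}\|+\|(Mx^+M')_{bl}\|\big\}+O_*(N^{-1}).$$
By (14), the first term has $\ell_2$ norm over all reassignments at most $O_*\{(\sum_a\|M_{ba}\|^2\|M'_{ab}\|^2)^{1/2}\}\lesssim N^{-1/2}$. Also by (14), every block of $Mx^+M'$ is within $O_*(N^{-1/2})$ of the corresponding block of $MxM'$, a matrix of norm $O_*(1)$. The whole gradient therefore has norm $O_*(N^{-1/2})$, and (ES) gives (c).

(d) Reassigning cell $b$ changes ${\rm tr}(Mx)$ by
$$\sum_a{\rm tr}(M_{aa}\dot x_a)-{\rm tr}\{\dot t_b(I+M_{bb}\dot t_b)^{-1}(Mx^+M)_{bb}\}.$$
By (14), the first term has $\ell_2$ norm $O_*(1)$ over all reassignments. By (c), the second equals $-{\rm tr}\{\dot t_bE(MxM)_{bb}\}+O_*(N^{-1/2})$. The difference between the two sides of (d) thus has mean zero and a gradient of norm $O_*(1)$.

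(e) By (7), reassigning cell $b$ changes $\chi^{\rm T}f$ by
$$(\dot\chi_b-\dot t_bg_b)^{\rm T}(I+M_{bb}\dot t_b)^{-1}f_b,$$
which is $O_*(1)$. Without the inverse factor, these changes form boundedly many regular arrays, to which (14) applies. When another cell is reassigned, $M_{bb}$ moves by $O_*(N^{-1})$ and the outer factors by $O_*(N^{-1/2})$. The inverse factor is $I+O_*(N^{-1/2})$, so it alters each entry of $\nabla^2(\chi^{\rm T}f)$ by only $O_*(N^{-1})$. ∎

### Proof of Lemma 4

Use $\zeta_i$ and $\partial_i$ as in the proof of Theorem 4. Lemma 1(i) gives $\theta_j^2\sum_{i\ne j}d_i\Gamma_{ij}^2\le(1-c/2)d_j$ for large $N$. By the Cauchy–Schwarz inequality,
$$\sum_i(d_id_i')^{1/2}|(\Phi\Lambda)_{ij}|\le(1-c/2)(d_jd_j')^{1/2}.$$
So $\Phi\Lambda$ is a contraction in a norm equivalent to $\ell_1$, which proves the first statement.

Let $F$ be a nonrandom diagonal matrix of signs, and put $\varphi=\Gamma^\circ Ff'$, so that $\|\varphi\|\lesssim N^{1/2}$. By (6) and Lemma 3(a), whose proof uses only the size of the entries of $e$,
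$$E(f^{\rm T}Ff')=e^{\rm T}Fe'-\sum_jE(t_jf_j\varphi_j)+O_*(N^{1/2}).$$
By (7), $\partial_jf_j\lesssim N^{-1/2}$ and
$$\partial_j\varphi_j=-\iota_{z'}\theta'_j(\Gamma^\circ FM')_{jj}f'_j+O_*(N^{-1/2}).$$
The vector $N^{1/2}M'_{\cdot j}$ is the field $f'$ generated by $e'=N^{1/2}\Gamma'^\circ_{\cdot j}$. Lemma 3(a) therefore gives $(\Gamma^\circ FM')_{jj}=\sum_iF_i\Phi_{ij}+O_*(N^{-1/2})$. Averaging over $Z_j$,
$$E(t_jf_j\varphi_j)=-\Lambda_j\,E(f_jf_j')\sum_iF_i\Phi_{ij}+O_*\{N^{-1/2}(1+E|\varphi_j|)\}.$$
Sum over $j$ and choose the signs in $F$. This yields $\|(I-\Phi\Lambda)E(f\circ f')-e\circ e'\|_1\lesssim N^{1/2}$. Since $(I-\Phi\Lambda)^{-1}=I+Q\Lambda$, (8) follows.

Apply (8) with $e=N^{1/2}\Gamma^\circ_{\cdot j}$ and $e'=N^{1/2}\Gamma'^\circ_{\cdot j}$. It shows that each column of $E(M\circ M')-Q$ has $\ell_1$ norm $O_*(N^{-1/2})$. The left side of (9) is $E\sum_i\tilde x_i(MxM')_{ii}$. By Lemma 3(c), we may replace $\tilde x$ by $E\tilde x$ at cost $O_*(N^{1/2})$. Exchanging the roles of the two arrays, we may then replace $x$ by $Ex$ at the same cost. Replacing $E(M\circ M')$ by $Q$ gives (9). ∎
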